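\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\pss}[2]{\langle #1,#2\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\adj}{adj}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\title{Supercyclic trace class perturbations of hyponormal operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{47A16, 47B20, 47A55, 47A15, 30C85}
\keywords{Hypercyclic and supercyclic operators, hyponormal operators, finite rank and trace class perturbations, hyperinvariant subspaces, analytic capacity}

\begin{document}

\begin{abstract}
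We prove that if a hyponormal operator has a supercyclic trace class perturbation, then it is normal and, apart from isolated eigenvalues of finite multiplicity, it is a multiple of a singular unitary operator. This fails in every larger Schatten class. The proof also shows that every non-scalar trace class perturbation of a normal operator has a non-trivial hyperinvariant subspace.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the dynamics of operators which are close to being normal. Let $H$ be a complex separable infinite dimensional Hilbert space. A bounded operator $T$ on $H$ is \emph{hypercyclic} if some orbit $\{T^nx \,;\, n\geq 0\}$ is dense in $H$, and \emph{supercyclic} if some projective orbit $\{cT^nx \,;\, n\geq 0,\ c\in\C\}$ is dense. It is \emph{mixing} if, for any two non-empty open sets $V$ and $W$, the set $T^n(V)$ meets $W$ for all large $n$; mixing operators are hypercyclic. Our general reference is \cite{BM}. An operator $S$ which is \emph{hyponormal}, i.e.\ satisfies $S^*S\geq SS^*$, is never hypercyclic (Kitai \cite{Ki}), and not even supercyclic (Bourdon \cite{Bo}). This obstruction is not stable in the operator norm: by a theorem of Herrero \cite{H1}, any normal operator whose spectrum is connected and meets the unit circle $\T$ is a limit of hypercyclic operators.

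\smallskip
Salas asked in \cite{S2} whether the obstruction survives a perturbation of finite rank. It does not. Shkarin \cite{Sh} found a hypercyclic rank $2$ perturbation of a unitary operator, and Grivaux \cite{G} lowered the rank to $1$. Other rank $1$ examples were obtained by means of model spaces in \cite{BL} and \cite{BKL}. For trace class perturbations, Salas had already shown in \cite{S1} that one can start from the identity. In all these examples the unperturbed operator is unitary, so that they leave the following question untouched for all other hyponormal operators.

\begin{question}\label{q}
Which hyponormal operators have a supercyclic perturbation of finite rank, or more generally of trace class?
\end{question}

Our main result says that the choice of a unitary operator was essentially forced. A unitary operator is called \emph{singular} if its spectral measure is singular with respect to the normalized Lebesgue measure $m$ on $\T$.

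\begin{theorem}\label{main}
Let $S$ be a hyponormal operator on $H$ and $K$ a trace class operator. If $T=S+K$ is supercyclic, then $S$ is normal and the spectrum of $T$ is contained in a circle $r\T$, $r\geq 0$. Moreover
$$S=rU\oplus D,$$
where $U$ is a singular unitary operator and $D$ is a diagonal operator whose eigenvalues lie outside $r\T$, have finite multiplicity, and accumulate only on $r\T$. Either summand may be absent. If $T$ is hypercyclic, then $r=1$.
\end{theorem}

Thus Salas' question has a negative answer for every non-normal hyponormal operator, and for every normal operator whose essential spectrum contains two points of different moduli. The summand $D$ can occur, since finitely many eigenvalues can always be moved by a finite rank perturbation. We do not determine which infinite sequences of isolated eigenvalues are possible. When there are no such eigenvalues, or when the perturbation is required to be small, we obtain a complete answer in the trace class. We state it for hypercyclicity, writing $\|\cdot\|_p$ for the norm of the Schatten class $\mathcal S_p$.

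\begin{theorem}\label{char}
For a hyponormal operator $S$ on $H$, the following are equivalent:
\begin{itemize}
\item[(a)] for every $\varepsilon>0$ there is $K$ with $\|K\|_1<\varepsilon$ such that $S+K$ is hypercyclic;
\item[(b)] for every $\varepsilon>0$ there is $K$ with $\|K\|_1<\varepsilon$ such that $S+K$ is mixing;
\item[(c)] $S$ is a singular unitary operator without isolated eigenvalues of finite multiplicity.
\end{itemize}
If $S$ has no isolated eigenvalue of finite multiplicity, they are also equivalent to:
\begin{itemize}
\item[(d)] $S+K$ is hypercyclic for some $K\in\mathcal S_1$.
\end{itemize}
\end{theorem}

The trace class is the right setting for these statements:

\begin{proposition}\label{sharp}
There exist a diagonal operator $D$ and an operator $K\in\bigcap_{p>1}\mathcal S_p$ such that $D+K$ is mixing and its spectrum contains the disc $\{|z|\leq 2\}$.
\end{proposition}

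The constructions of \cite{Sh} and \cite{G} produce eigenvectors of $T$. Here we have to produce vectors with a controlled orbit under $T^*$, for an arbitrary perturbation of an arbitrary normal operator. They are provided by the next theorem, which says that the whole spectrum is localizable in the sense of \cite{EP}.

\begin{theorem}\label{loc}
Let $T=N+K$, where $N$ is normal and $K\in\mathcal S_1$. For every $\lambda\in\sigma(T)$ and every $\rho>0$ there is a non-zero vector $y$ such that
$$\sup_{k\geq 0}\ \rho^{-k}\,\|(T-\lambda)^{*k}y\|<+\infty .$$
\end{theorem}

\begin{corollary}\label{hyper}
A trace class perturbation of a normal operator which is not a multiple of the identity has a non-trivial closed hyperinvariant subspace.
\end{corollary}

Results of this kind are classical when $\sigma(N)$ lies on a smooth curve \cite{RR}. For general spectra they were obtained under summability or regularity assumptions on the perturbation; see \cite{FJKP}, \cite{FX}, \cite{PY}, \cite{GG1} and \cite{GG2}. Very recently Guo, Jiang, Wang and Zhu \cite{GJWZ} solved the \emph{invariant} subspace problem for trace class perturbations of subnormal operators, and with it problems of Halmos and Pearcy. We do not use their work. We have not compared the two arguments in detail, and Theorem \ref{loc} and its corollary may overlap with what can be extracted from theirs.

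\smallskip
The usual way to construct spectral subspaces is to integrate the resolvent along a well chosen contour. We choose no contour. We show instead that a certain estimate holds at one point at least of \emph{every} arc of definite diameter, and we conclude by the maximum principle. The one deep tool is Tolsa's theorem on analytic capacity \cite{T1}. Combining capacity with the maximum principle is an idea from the theory of bounded point evaluations, see \cite{Th}, \cite{Br} and \cite{ARS}. In Section 2 we reduce Theorem \ref{main} to two statements about normal operators. These are proved in Section 3. Theorem \ref{char} and Proposition \ref{sharp} are proved in Section 4.

\section{Main ingredients of the proof of Theorem \ref{main}}

\subsection{Cyclic direct sums of rotations}

For an operator $T$ on $H$ and $n\geq 1$, we put $\alpha=e^{2\pi i/n}$ and
$$T^{[n]}=T\oplus\alpha T\oplus\cdots\oplus\alpha^{n-1}T .$$
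If $x$ is supercyclic for $T$, its projective orbit remains dense after removing the line $\C x$. Hence $T$ has dense range, and all non-zero vectors of this projective orbit are supercyclic.

\begin{lemma}\label{rot}
If $T$ is supercyclic, then $T^{[n]}$ is cyclic for every $n\geq 1$.
\end{lemma}

\begin{proof}
By Ansari's theorem \cite{A}, a supercyclic vector $x$ for $T$ is supercyclic for $T^n$. Let $\mathcal M$ be the closed linear span of the orbit of $(x,\ldots,x)$ under $T^{[n]}$, and let $0\leq l<n$. Then $\mathcal M$ contains $(\alpha^{jl}T^lT^{nk}x)_{0\leq j<n}$ for all $k\geq 0$. It therefore contains $(\alpha^{jl}T^lv)_j$ for all $v\in H$, and also $(\alpha^{jl}v)_j$ since $T^l$ has dense range. As the matrix $(\alpha^{jl})$ is invertible, $\mathcal M=H^n$.
\end{proof}

The next lemma is a form of the Berger--Shaw inequality \cite{BS} due to Voiculescu \cite{V}, whose short proof we recall. The idea of playing such trace estimates against the cyclicity of high powers goes back to Berger \cite{Be}.

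\begin{lemma}\label{bs}
If $S$ is hyponormal, $K\in\mathcal S_2$ and $T=S+K$ is cyclic, then $\tr(S^*S-SS^*)\leq\|T\|^2$.
\end{lemma}

\begin{proof}
Let $x$ be a cyclic vector and $P_k$ the orthogonal projection onto the span of $x,\ldots,T^kx$. The $P_k$ increase strongly to $I$, so $\|(I-P_k)K\|_2\to0$. The operator $(I-P_k)TP_k$ has rank at most $1$. Hence $\|(I-P_k)SP_k\|_2\leq\|T\|+o(1)$, and
$$\tr P_k(S^*S-SS^*)P_k=\|(I-P_k)SP_k\|_2^2-\|(I-P_k)S^*P_k\|_2^2\leq\|T\|^2+o(1).$$
Since $S^*S-SS^*\geq0$, the left-hand side increases to its trace.
\end{proof}

\subsection{An obstruction to cyclicity on the unit circle}

The singularity of $U$ will come from the following relative of the Kato--Rosenblum theorem. It is proved in Section 3, together with Theorem \ref{loc}.

\begin{proposition}\label{mult}
Let $N$ be normal and $K\in\mathcal S_1$. Suppose that there are a Borel set $F\subseteq\T$ with $m(F)>0$ and a bounded surjection $J:H\to L^2(F,m;\C^2)$ such that $(JNv)(z)=z\,(Jv)(z)$ for all $v\in H$. Then $N+K$ is not cyclic.
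\end{proposition}

\subsection{Proofs modulo the analytic step}

\begin{proof}[Proof of Theorem \ref{main} modulo Theorem \ref{loc} and Proposition \ref{mult}]
We establish in turn the normality of $S$, the location of the spectrum and the singularity of $U$.

\smallskip
$\bullet$ The operator $T^{[n]}$ is cyclic by Lemma \ref{rot}, and it is a trace class perturbation of the hyponormal operator $S^{[n]}$. Lemma \ref{bs} gives $n\tr(S^*S-SS^*)\leq\|T\|^2$ for every $n$. So $S$ is normal.

\smallskip
$\bullet$ The passage from Theorem \ref{loc} to the location of the spectrum is a standard argument, compare \cite{FMM}. Suppose that $\lambda,\mu\in\sigma(T)$ and $|\lambda|<|\mu|$. Choose $\rho>0$ such that $a=|\lambda|+\rho$ is smaller than $b=|\mu|-\rho$. Theorem \ref{loc} gives non-zero vectors $y,w$ and a constant $C$ with
$$\|(T-\lambda)^{*k}y\|\leq C\rho^k\quad\text{and}\quad\|(T-\mu)^{*k}w\|\leq C\rho^k\qquad(k\geq0).$$
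By the binomial formula, $\|T^{*n}y\|\leq Ca^n$. By the binomial series, the vectors
$$w_n=\sum_{k\geq0}\binom{-n}{k}\,\overline\mu^{\,-n-k}\,(T-\mu)^{*k}w$$
satisfy $T^{*n}w_n=w$ and $\|w_n\|\leq Cb^{-n}$. Since supercyclic vectors are dense, there is one, $x$, with $\pss{x}{w}\neq0$. We have
$$|\pss{x}{w}|=|\pss{T^nx}{w_n}|\leq Cb^{-n}\|T^nx\|\quad\text{and}\quad|\pss{T^nx}{y}|\leq Ca^n\|x\| .$$
Hence $\pss{T^nx}{y}/\|T^nx\|\to0$. The projective orbit of $x$ then meets the non-empty open set $\{v\,;\,2|\pss{v}{y}|>\|v\|\,\|y\|\}$ along finitely many lines only, which contradicts its density.

Thus $\sigma(T)\subseteq r\T$ for some $r\geq0$. If $r<1$ all orbits tend to $0$, and if $r>1$ all non-zero orbits tend to infinity, so $r=1$ when $T$ is hypercyclic. The essential spectrum of $S$ is that of $T$, so it lies in $r\T$. The spectral theorem now gives $S=rU\oplus D$, with $U$ unitary and $D$ as in the statement. If $r=0$ we take $U=I$, and the proof is complete in this case.

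\smallskip
$\bullet$ Let $r>0$. Dividing by $r$, we may assume that $r=1$. If $U$ is not singular, then $S$ has a direct summand which is unitarily equivalent to multiplication by $z$ on $L^2(F_0,m)$, with $m(F_0)>0$. Take $n>1/m(F_0)$. Two of the sets $\alpha^jF_0$, $0\leq j<n$, intersect in a set $F$ of positive measure. So multiplication by $z$ on $L^2(F,m;\C^2)$ is a direct summand of $S^{[n]}$. By Proposition \ref{mult}, $T^{[n]}$ is not cyclic, contrary to Lemma \ref{rot}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{hyper} modulo Theorem \ref{loc}]
Let $T=N+K$. If $\sigma(T)=\{\lambda\}$, then the essential spectrum of $N$ is $\{\lambda\}$. So $T-\lambda$ is a non-zero compact operator, and Lomonosov's theorem \cite{L} applies. Otherwise choose distinct points $\lambda,\mu\in\sigma(T)$ and $0<\rho<|\lambda-\mu|/2$, and put
$$\mathcal M=\{x\in H\,;\ \sup_k\rho^{-k}\|(T-\lambda)^kx\|<+\infty\}.$$
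This linear subspace is invariant under every operator commuting with $T$, and it is non-zero by Theorem \ref{loc} applied to $T^*$. The same theorem gives $y\neq0$ with $\|(T-\mu)^{*k}y\|=O(\rho^k)$. For $x\in\mathcal M$, expanding $\big((T-\lambda)-(T-\mu)\big)^k$ yields
$$(\mu-\lambda)^k\pss{x}{y}=\sum_{j=0}^k(-1)^j\binom kj\pss{(T-\lambda)^{k-j}x}{(T-\mu)^{*j}y}=O\big((2\rho)^k\big).$$
Hence $y\perp\mathcal M$, and the closure of $\mathcal M$ is the required subspace.
\end{proof}

\section{The analytic step}

In this section $N$ is a normal operator with spectral measure $E$, and $T=N+K$ with $K\in\mathcal S_1$. We write $K=AB$, where $A$ and $B$ are Hilbert--Schmidt operators on $H$.

\subsection{A weak type inequality}

For a complex Borel measure $\nu$ on $\C$, with total variation $\|\nu\|$, let
$$\mathcal C_*\nu(z)=\sup_{\varepsilon>0}\Big|\int_{|\zeta-z|>\varepsilon}\frac{d\nu(\zeta)}{\zeta-z}\Big| .$$
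We call a probability measure $\omega$ on $\C$ \emph{$c$-admissible} if it has no atoms and
$$\omega(\{\mathcal C_*\nu>t\})\leq c\,\|\nu\|/t\qquad\text{for all }\nu\text{ and all }t>0 .$$

\begin{theorem}\label{tolsa}
There is an absolute constant $c_0$ such that every compact connected set $\Gamma\subseteq\C$ of diameter at least $1/4$ carries a $c_0$-admissible measure. The measure $m$ is $c$-admissible for some $c$.
\end{theorem}

This is a combination of known results. The analytic capacity of $\Gamma$ is at least a quarter of its diameter. By Tolsa's theorem \cite{T1} (see also \cite[Theorems 4.14 and 6.1]{T2}), $\Gamma$ therefore carries a positive measure $\tau$, of mass bounded below by an absolute constant, with two properties: every disc of radius $s$ has measure at most $s$, and the truncated Cauchy transforms have norm at most $1$ on $L^2(\tau)$. Any measure with these two properties satisfies $\tau(\{\mathcal C_*\nu>t\})\leq C\|\nu\|/t$ for all complex measures $\nu$, with $C$ absolute (\cite{NTV}, \cite[Chapter 2]{T2}). It remains to normalize $\tau$. A multiple of $m$ has the same two properties, by the $L^2$ theory of the conjugate function.

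\smallskip
For $z\in\C$ and $k\geq1$, let
$$R_k(z)=\int_{|\zeta-z|>1/k}\frac{dE(\zeta)}{\zeta-z}.$$
If $Y$ is a Hilbert--Schmidt operator with values in $H$, we put
$$Y^\sharp(z)=\sup_{k\geq1}\|BR_k(z)Y\|_2 .$$
This applies in particular to vectors of $H$, seen as operators from $\C$ to $H$.

\begin{lemma}\label{weak}
If $\omega$ is $c$-admissible, then $\omega(\{Y^\sharp>t\})\leq 3c\,\|B\|_2\|Y\|_2/t$ for all $t>0$.
\end{lemma}

\begin{proof}
The formula $\nu(\delta)=BE(\delta)Y$ defines a measure with values in the Hilbert space $\mathcal S_2$, and $BR_k(z)Y$ is its Cauchy integral truncated at $1/k$. For any finite Borel partition $(\delta_i)$ of $\C$,
$$\sum_i\|\nu(\delta_i)\|_2\leq\sum_i\|BE(\delta_i)\|_2\,\|E(\delta_i)Y\|_2\leq\|B\|_2\|Y\|_2 .$$
So it suffices to extend the admissibility inequality, with constant $3c$, to Hilbert space valued measures $\nu$ of finite variation, the supremum being taken over $\varepsilon=1/k$. Composing with an increasing sequence of finite rank orthogonal projections, we may assume that $\nu$ takes its values in $\C^d$.

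We use the randomization of Marcinkiewicz and Zygmund. Let $\xi$ be a standard complex Gaussian vector in $\C^d$, and let $\nu_\xi=\pss{\nu}{\xi}$. For non-zero $v\in\C^d$ we have
$$\mathbb E|\pss{v}{\xi}|\leq\|v\|\quad\text{and}\quad\mathbb P(|\pss{v}{\xi}|\geq\|v\|)=1/e .$$
The first fact gives $\mathbb E\|\nu_\xi\|\leq\|\nu\|$. Let $\Omega$ be the set of points at which one of the truncated integrals of $\nu$ has norm greater than $t$. The second fact gives $\mathbb P(\mathcal C_*\nu_\xi(z)>t)\geq1/3$ for $z\in\Omega$. By Fubini's theorem,
$$\omega(\Omega)\leq3\,\mathbb E\,\omega(\{\mathcal C_*\nu_\xi>t\})\leq3c\,\|\nu\|/t .\qedhere$$
\end{proof}

\subsection{A substitute for the resolvent}

Fix a free ultrafilter on the positive integers. For $z\in\C$, consider the linear subspace $H_z=\{v\in H\,;\,v^\sharp(z)<+\infty\}$. For $v\in H_z$, let $\Phi_zv$ be the weak limit of $BR_k(z)v$ along the ultrafilter. The linear map $\Phi_z:H_z\to H$ plays the role of $B(N-z)^{-1}$. We will only use it pointwise, so that no question of measurability arises. If $Y^\sharp(z)<+\infty$, then $\Ran Y\subseteq H_z$, and weak lower semicontinuity of the norm gives
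\begin{equation}\label{e1}
\|\Phi_zY\|_2\leq Y^\sharp(z).
\end{equation}

We say that $z$ is \emph{regular} if it is not an eigenvalue of $N$ and $A^\sharp(z)<+\infty$. Since $N$ has at most countably many eigenvalues, Lemma \ref{weak} shows that almost every point is regular with respect to any admissible measure. At a regular point, the operator
$$M_z=\Phi_zA$$
is Hilbert--Schmidt. Moreover $R_k(z)(N-z)=E(\{|\zeta-z|>1/k\})$ tends strongly to $I$, so that $\Ran(N-z)\subseteq H_z$ and $\Phi_z(N-z)=B$. Consequently $\Ran(T-z)\subseteq H_z$, and
\begin{equation}\label{e2}
\Phi_z(T-z)=(I+M_z)B\qquad\text{for every regular }z .
\end{equation}

\subsection{Proof of Theorem \ref{loc}}

Replacing $T$ by $2(T-\lambda)/\rho$, we may assume that $\lambda=0$ and $\rho=2$. We suppose that
\begin{equation}\label{e3}
\sup_k2^{-k}\|T^{*k}y\|=+\infty\qquad\text{for every }y\neq0,
\end{equation}
and we prove that $T$ is invertible. For a polynomial $f(z)=\sum_kz^kf_k$ with coefficients in $H$ or in $\mathcal S_2$, let
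$$\tn{f}=\sum_k2^k\|f_k\|_2\qquad\text{and}\qquad f^\flat(z)=\sum_kf_k^\sharp(z).$$
By \eqref{e1}, we have $\|\Phi_zf(z)\|_2\leq f^\flat(z)$ whenever $|z|\leq1$ and $f^\flat(z)<+\infty$. Put $\kappa=1+6c_0\|B\|_2$. If $\omega$ is $c_0$-admissible, Lemma \ref{weak} gives
\begin{equation}\label{e4}
\omega(\{f^\flat>t\})\leq\sum_k\omega(\{f_k^\sharp>2^{-k-1}t\})\leq\kappa\,\tn{f}/t .
\end{equation}

\smallskip
\emph{Step 1: the polynomials $(T-z)f(z)$ are dense, for the norm $\tn{\cdot}$, among all $H$-valued polynomials.}

A continuous linear functional for this norm has the form $f\mapsto\sum_k\pss{f_k}{y_k}$, with $\|y_k\|=O(2^k)$. If it vanishes on $(T-z)z^kv$ for all $k$ and $v$, then $y_{k+1}=T^*y_k$ for all $k$. By \eqref{e3}, all the $y_k$ are zero. The claim follows from the Hahn--Banach theorem.

Now approximate $A$ in $\mathcal S_2$ by an operator of finite rank, and apply Step 1 to each of its finitely many non-zero columns in a suitable orthonormal basis. We obtain an $\mathcal S_2$-valued polynomial $G$ such that
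$$W(z)=A+(T-z)G(z)\quad\text{satisfies}\quad\tn{W}\leq\frac1{8\kappa}.$$
We fix $G$ once and for all, and put $L=\sup_{|z|\leq1}\|I+BG(z)\|$.

\smallskip
\emph{Step 2: let $f$ be an $H$-valued polynomial and $h(z)=(T-z)f(z)$. Every compact connected subset $\Gamma$ of the unit disc of diameter at least $1/4$ contains a point $z$ at which}
\begin{equation}\label{e5}
\|Bf(z)\|\leq8\kappa L\,\tn{h}.
\end{equation}

Let $\omega$ be a $c_0$-admissible measure on $\Gamma$, as given by Theorem \ref{tolsa}. By \eqref{e4}, each of the sets $\{W^\flat>1/2\}$ and $\{h^\flat>4\kappa\tn{h}\}$ has measure at most $1/4$. So there is a regular point $z\in\Gamma$ which belongs to neither of them. At this point, \eqref{e2} gives $\Phi_zW(z)=M_z+(I+M_z)BG(z)$, that is,
$$(I+M_z)\big(I+BG(z)\big)=I+\Phi_zW(z).$$
The right-hand side is invertible, with an inverse of norm at most $2$. Hence $I+M_z$ is onto. Since $M_z$ is compact, $I+M_z$ is invertible, and
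$$\|(I+M_z)^{-1}\|=\big\|\big(I+BG(z)\big)\big(I+\Phi_zW(z)\big)^{-1}\big\|\leq2L .$$
Using \eqref{e2} again, we have $(I+M_z)Bf(z)=\Phi_zh(z)$, and this vector has norm at most $4\kappa\tn{h}$. This proves \eqref{e5}.

\smallskip
\emph{Step 3: inequality \eqref{e5} holds at every point of the disc $\{|z|\leq1/2\}$.}

Suppose that it fails at $z_0$, with $|z_0|\leq1/2$. The points of the open unit disc at which \eqref{e5} fails form an open set; let $\Omega$ be its component containing $z_0$. If $\Omega$ were contained in $\{|z|<3/4\}$, then \eqref{e5} would hold on $\partial\Omega$, and hence at $z_0$ by the maximum principle. So $\Omega$ contains a point of modulus at least $3/4$. An arc joining this point to $z_0$ inside $\Omega$ contradicts Step 2.

\smallskip
\emph{Step 4: conclusion.}

Since $(N-z)f(z)=h(z)-ABf(z)$, Step 3 gives a constant $C$, independent of $f$, such that
$$\|(N-z)f(z)\|\leq C\,\tn{h}\qquad\text{for }|z|\leq1/2 .$$
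Let $P=E(\{|\zeta|\leq1/4\})$. On the circle $|z|=1/2$ we have $\|Pf(z)\|\leq4\|(N-z)f(z)\|$, so $\|Pf(0)\|\leq4C\tn{h}$ by the maximum principle. Also $\|(I-P)f(0)\|\leq4\|Nf(0)\|\leq4C\tn{h}$. Therefore
\begin{equation}\label{e6}
\|f(0)\|\leq8C\,\tn{(T-z)f}\qquad\text{for every $H$-valued polynomial }f .
\end{equation}
Let $v\in H$. By Step 1 there are polynomials $f^{(n)}$ with $\tn{(T-z)f^{(n)}-v}\to0$. By \eqref{e6} the vectors $f^{(n)}(0)$ form a Cauchy sequence, and its limit $x$ satisfies $Tx=v$. So $T$ is onto. Its compact perturbation $N$ then has closed range of finite codimension. Being normal, $N$ is Fredholm of index $0$, and hence so is $T$. Thus $T$ is invertible. \qed

\subsection{Proof of Proposition \ref{mult}}

All ``almost everywhere'' statements refer to $m$ on $F$. The operator $JA$ is Hilbert--Schmidt, so it has a kernel: there are bounded operators $a_z:H\to\C^2$ such that, for each $g\in H$, we have $(JAg)(z)=a_zg$ almost everywhere. For regular $z\in F$, define
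$$L_z:H\to\C^2\oplus H,\qquad L_zg=\big(a_zg,\ (I+M_z)g\big).$$
This is a compact perturbation of $g\mapsto(0,g)$, hence a Fredholm operator of index $-2$. Its range is closed and has codimension at least $2$.

For each $v\in H$, the vector $\Lambda_zv=\big((Jv)(z),\Phi_zv\big)$ is defined almost everywhere, by Theorem \ref{tolsa} and Lemma \ref{weak}. For fixed $v$ and $g$, the assumption on $J$ and \eqref{e2} give, almost everywhere,
\begin{equation}\label{e7}
\Lambda_zTv=z\,\Lambda_zv+L_zBv\qquad\text{and}\qquad L_zg=\Lambda_zAg+(0,g).
\end{equation}
Suppose that $T$ has a cyclic vector $x$. For almost every $z$, the subspace
$$V_z=\Ran L_z+\C\,\Lambda_zx$$
of $\C^2\oplus H$ is closed and proper. By induction from \eqref{e7}, it contains $\Lambda_zT^nx$ for all $n\geq0$.

Given $v\in H$, choose $v_k$ in the linear span of the orbit of $x$ with $\|v-v_k\|\leq4^{-k}$. By Lemma \ref{weak} and Chebyshev's inequality, the sets
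$$\{(v-v_k)^\sharp>2^{-k}\}\qquad\text{and}\qquad\{\|J(v-v_k)(z)\|>2^{-k}\}$$
have summable measures. The Borel--Cantelli lemma shows that $\Lambda_zv_k\to\Lambda_zv$ almost everywhere. Thus, for each $v\in H$, we have $\Lambda_zv\in V_z$ almost everywhere.

Apply this first to $v=Ae_j$, where $(e_j)$ is an orthonormal basis of $H$. By \eqref{e7}, $V_z$ contains all the vectors $(0,e_j)$, and hence $\{0\}\oplus H$, for almost every $z$. Apply it next to two vectors whose images under $J$ are the constant functions $(1,0)$ and $(0,1)$. We find that $V_z=\C^2\oplus H$ almost everywhere, a contradiction. \qed

\section{The converse, and optimality of the trace class}

Both constructions rest on the following criterion, due to Grivaux and Shkarin, which extends the result of \cite{S1}; see \cite[Chapter 2]{BM}. \emph{If the subspaces $\ker(T-\lambda)^n\cap\Ran(T-\lambda)^n$, for $\lambda\in\T$ and $n\geq1$, span a dense subspace, then $T$ is mixing.}

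Call an operator $Z$ on $\ell_2$ a \emph{generalized backward shift} if its matrix is strictly upper triangular and all the entries just above the diagonal are non-zero. Such a $Z$ maps the span of the first $n+1$ basis vectors onto the span of the first $n$. Hence each finitely supported vector lies in $\ker Z^n\cap\Ran Z^n$ for large $n$. It follows that
\begin{equation}\label{e8}
\text{any bounded operator }\bigoplus_k\lambda_k(I+Z_k)\text{ is mixing,}
\end{equation}
provided that $\lambda_k\in\T$ and the $Z_k$ are generalized backward shifts.

\subsection{Proof of Theorem \ref{char}}

Clearly (b) implies (a), and (a) implies (d). If $S$ has no isolated eigenvalue of finite multiplicity, then (d) implies (c) by Theorem \ref{main}.

Assume (a). Then $S$ is normal by Theorem \ref{main}. If $S$ had an isolated eigenvalue of finite multiplicity, every sufficiently small perturbation of $S$ would have a non-zero Riesz projection of finite rank. Its adjoint would have an eigenvalue, which is impossible for a hypercyclic operator. So (a) implies (c).

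Assume (c), and let $\varepsilon>0$. Cutting the circle at a point which is not an eigenvalue, write $S=e^{iX}$, where $X$ is self-adjoint, has singular spectral measure and has no isolated eigenvalue of finite multiplicity. We perturb $X$ three times.

\smallskip
$\bullet$ By a theorem of Carey and Pincus \cite{CP}, a self-adjoint operator with singular spectral measure has diagonal self-adjoint perturbations of arbitrarily small trace norm. Choose one, $X_1$, with $\|X_1-X\|_1<\varepsilon$.

\smallskip
$\bullet$ By Kato's inequality for discrete spectra \cite{Ka}, the distances to $\sigma(X)$ of the eigenvalues of $X_1$, counted with multiplicity, have sum at most $\|X_1-X\|_1$. Move each of them to a nearest point of $\sigma(X)$. This gives a diagonal operator $X_2$, with $\|X_2-X_1\|_1<\varepsilon$, whose diagonal entries $d_n$ all belong to its essential spectrum.

\smallskip
$\bullet$ We split the indices into infinite classes. At stage $s\geq1$, open a class numbered $s$ with the least index $n$ not yet used, and put $t_s=d_n$. Then, for each $k\leq s$, add to class $k$ an unused index $n$ with $|d_n-t_k|<\varepsilon2^{-k-s}$. This is possible because $t_k$ is in the essential spectrum. Replacing $d_n$ by $t_k$ on class $k$ gives $X_3=\bigoplus_kt_kI$, with infinite dimensional summands and $\|X_3-X_2\|_1<\varepsilon$.

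\smallskip
We have $\|e^{iX_3}-S\|_1\leq\|X_3-X\|_1<3\varepsilon$. Let $Z_k$ be a backward shift with positive weights of sum $\varepsilon2^{-k}$. The operator $\bigoplus_ke^{it_k}(I+Z_k)$ is mixing by \eqref{e8}, and its distance to $S$ in the trace norm is less than $4\varepsilon$. This proves (b). \qed

\subsection{Proof of Proposition \ref{sharp}}

We carry an eigenvalue to the point $1$ along a chain of small discs, in the spirit of the approximation of normal operators by nilpotent ones \cite{H2}. Each disc costs a rank $1$ perturbation whose norm is comparable to its radius. The superscript $t$ denotes transposition.

\begin{lemma}\label{abs}
Let $T_0$ be a square matrix with spectrum $\{a\}$, let $|a-c|<\rho$ and let $\eta>0$. There are a diagonal matrix $D$ with spectrum in $\{|z-c|<2\rho\}$, a rank $1$ matrix $R$ with $\|R\|\leq2\rho$, and a matrix $T_1$ with spectrum $\{c\}$, such that $\|T_1-T_0\oplus(D+R)\|_1<\eta$.
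\end{lemma}

\begin{proof}
We may assume that $c=0$ and $\rho=1$. After triangularizing $T_0$ and slightly changing the entries just above the diagonal, we may also assume that $T_0$ has a cyclic vector $v_0$. Let $P(z)=(z-a)^d$ be its characteristic polynomial, and write
$$z^{n+d}=P(z)Q_n(z)+r_n(z),\qquad\deg r_n<d .$$
Fix $\theta$ with $|a|<\theta<1$. As $r_n$ is a Taylor polynomial of $z^{n+d}$ at $a$, its coefficients are $o(\theta^n)$. Hence, uniformly on $\{|z|\geq\theta\}$,
$$Q_n(z)=\frac{z^{n+d}}{P(z)}\,(1+o(1))\qquad\text{and}\qquad\frac{Q_n'(z)}{Q_n(z)}=\frac nz\,(1+o(1)).$$
So $Q_n\to0$ uniformly on each disc $\{|z|\leq s\}$ with $s<1$, and $|Q_n|\to\infty$ uniformly on $\{|z|\geq s\}$ for each $s>1$. The roots $z_1,\ldots,z_n$ of $Q_n-1$ therefore approach $\T$ uniformly, and $|Q_n'(z_j)|=n(1+o(1))$. In particular they are simple for large $n$.

Let $D=\mathrm{diag}(z_j)$, choose $u\in\C^n$ with $u_j^2=1/Q_n'(z_j)$, and put $R=-uu^t$. Then $\|R\|=\|u\|^2\to1$. By partial fractions, $u^t(z-D)^{-1}u=1/(Q_n(z)-1)$, whence
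$$\det(z-D-R)=Q_n(z)\qquad\text{and}\qquad u^t(z-D-R)^{-1}u=1/Q_n(z).$$
For $v,w\in\C^d$, taking a Schur complement shows that
$$T_1=\begin{pmatrix}T_0&vu^t\\ uw^t&D+R\end{pmatrix}\quad\text{satisfies}\quad\det(z-T_1)=P(z)Q_n(z)-w^t\adj(z-T_0)\,v .$$
Since $v_0$ is cyclic, the map $w\mapsto w^t\adj(z-T_0)v_0$ is a linear bijection from $\C^d$ onto the polynomials of degree less than $d$. Let $w_n$ be the preimage of $-r_n$; then $w_n\to0$. Take $v=\delta_nv_0$ and $w=w_n/\delta_n$, where $\delta_n=\|w_n\|^{1/2}+1/n$. Then $\det(z-T_1)=z^{n+d}$, and both $v$ and $w$ tend to $0$. Any large enough $n$ will do.
\end{proof}

Let $|\lambda|\leq2$ and $p>1$. Divide the segment from $\lambda$ to $1$ into $s$ equal parts. Starting from the $1\times1$ matrix $(\lambda)$, apply Lemma \ref{abs} $s$ times with $\rho=4/s$, taking as $c$ the successive points of the subdivision. We obtain a matrix with spectrum $\{1\}$ which is, up to an error of arbitrarily small trace norm,
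$$(\lambda\oplus D_1\oplus\cdots\oplus D_s)+(0\oplus R_1\oplus\cdots\oplus R_s).$$
The first term is diagonal, of norm at most $10$. The second has $\mathcal S_p$-norm at most $8s^{1/p-1}$, which tends to $0$ as $s\to\infty$.

Take the direct sum of this matrix with the identity of $\ell_2$, and choose an orthonormal basis in which the result is upper triangular. An arbitrarily small trace class change of the entries just above the diagonal turns it into $I+Z$, with $Z$ a generalized backward shift. So $I+Z$ can be made as close as we wish, in $\mathcal S_p$, to a diagonal operator of norm at most $10$ having $\lambda$ as an eigenvalue.

Now let $(\lambda_k)$ be dense in $\{|z|\leq2\}$. For each $k$, write in this way $I+Z_k=D^{(k)}+K^{(k)}$, where $\lambda_k$ is an eigenvalue of the diagonal operator $D^{(k)}$ and $\|K^{(k)}\|_{1+1/k}\leq2^{-k}$. Put $D=\bigoplus_kD^{(k)}$ and $K=\bigoplus_kK^{(k)}$. Then $K\in\mathcal S_p$ for all $p>1$, and $D+K$ is mixing by \eqref{e8}. Its spectrum contains the essential spectrum of $D$, and hence the disc $\{|z|\leq2\}$. \qed

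\end{document}
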